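\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{Defi}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Loss}{\operatorname{Loss}}
\newcommand{\cov}{\operatorname{cover}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Z}{\mathcal{Z}}

\title{\bf The Exact Performance of Local Algorithms\\ for Random MAX K-SAT with Large K}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{{\bf Keywords:} Random K-SAT, MAX-SAT, Local Algorithms, Overlap Gap Property}

\begin{abstract}
A random K-SAT formula with $n$ variables and $cn$ clauses is satisfiable up to $c\approx 2^K\ln 2$, but efficient algorithms are known to find solutions only up to $c\approx 2^K\ln K/K$. We determine how well a local algorithm can do beyond this point. Let $c=\kappa 2^K\ln K/K$, where $\kappa\ge1$ is fixed. We prove that the smallest fraction of clauses which a local algorithm leaves violated is
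\[
2^{-K}\Big[\big(1-\kappa^{-1/2}\big)^2+o(1)\Big],\qquad K\to\infty .
\]
This value is attained by an algorithm which runs in linear time. The lower bound holds for every algorithm, local or not, whose output changes in $o(\sqrt n)$ coordinates, in root mean square, when a random clause is added.

The same method gives the optimal value for random MAX K-XOR. We also show that, for every fixed $K$ and $c$, polynomials of degree $o(\ln n)$ do no better than local algorithms, so both lower bounds apply to them as well.
\end{abstract}

\section{Introduction}

This paper is about solving a sparse random optimization problem by a rule which sets each variable after inspecting a bounded neighborhood of it. Gamarnik \cite{Gam04} showed that for a linear programming relaxation of random K-SAT such rules are asymptotically optimal. From this he deduced that the scaled distance to feasibility has a limit, which undergoes a phase transition at a critical density. He asked how the limit behaves near the transition. He also explained why rules based on neighborhoods should not be expected to handle K-SAT itself.

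That expectation has been confirmed: for large $K$, local algorithms fail to find solutions of random K-SAT in most of the range where solutions exist \cite{BH}. The quantitative question remains. What is the distance to feasibility of the best assignment a local rule can produce? We answer it for large $K$, throughout the range of densities in which the answer passes from zero to that of a random assignment. Let $\mu=2^{-K}cn$ be the expected number of clauses violated by a random assignment, and let $h=n\ln K/K$. When $\mu/h\geq 1$ is fixed, the best local algorithm violates
\[
\big(\sqrt{\mu}-\sqrt h\big)^2
\]
clauses, up to an error which is a vanishing fraction of $\mu$ as $K\to\infty$. Thus the limiting curve leaves zero at $c=2^K\ln K/K$, and it does so quadratically.

The formula has a simple explanation. Suppose an assignment violates $\theta\mu$ clauses and is otherwise typical. Flipping a variable repairs a Poisson number of clauses with mean $\theta\kappa\ln K$, and breaks a Poisson number with mean $\kappa\ln K$. The fraction of variables which can be flipped without loss is therefore about $K^{-\kappa(1-\sqrt\theta)^2}$. One has to flip a fraction of order $1/K$ of the variables in order to touch a constant fraction of the clauses. So progress should be possible exactly when $\kappa(1-\sqrt\theta)^2<1$.

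It is not hard to turn this into an algorithm. The difficulty is the converse, because an algorithm is free to produce atypical assignments with many flippable variables. We use a first moment argument for a family of correlated formulas, as in the literature on the overlap gap property. The family of assignments to which we apply it is not the output of the given algorithm. We first replace the algorithm by a near-minimizer of a penalized objective. The minimizing property forces the flips we observe to repair about as many clauses as they break, and this condition produces the exact constant.

Section \ref{sec:background} reviews earlier work. Section \ref{sec:model} states the results and outlines the proofs, and Section \ref{sec:prelim} collects some tools. The algorithm is analyzed in Section \ref{sec:alg}. Sections \ref{sec:ladders}--\ref{sec:finish} prove the lower bounds. Section \ref{sec:poly} treats low degree polynomials, and Section \ref{sec:discussion} lists open problems.

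\section{Background: random K-SAT and the limits of local algorithms}\label{sec:background}

\subsection{Satisfiability and MAX K-SAT}

The conjectures on random K-SAT recorded in \cite{Gam04} are now largely settled. The minimum number of violated clauses, divided by $n$, converges \cite{FL,BGT}. A limiting satisfiability threshold exists. This was proved for large $K$ by Ding, Sly and Sun \cite{DSS}, and recently for all $K$ by Carenini \cite{Car}, with a second proof in \cite{OAI}; see \cite{Gam26} for an exposition. The threshold is $2^K\ln2-O(K)$ \cite{AP}. Bounds on the optimum above the threshold are in \cite{CGHS,ANP}. At the densities considered here, the true optimum is zero.

The algorithm Fix of Coja-Oghlan \cite{Fix} finds a satisfying assignment when $c=\kappa2^K\ln K/K$ with $\kappa<1$ and $K$ large. At $\kappa=1$, to leading order, the set of solutions shatters into well separated clusters, apart from an exponentially small part \cite{ACO}.

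\subsection{Lower bounds for local algorithms}

Gamarnik and Sudan \cite{GS1} introduced the overlap gap method to show that local algorithms cannot find nearly largest independent sets in sparse random graphs. Rahman and Vir\'ag \cite{RV} found the exact asymptotic value for that problem, and Wein \cite{Wein} extended their result to low degree polynomials. Gamarnik and Sudan \cite{GS2} applied the method to the not-all-equal variant of K-SAT. Chen, Gamarnik, Panchenko and Rahman \cite{CGPR} proved that local algorithms are suboptimal for a hypergraph max-cut problem of XOR type.

The closest work is that of Bresler and Huang \cite{BH}. They proved that for $\kappa>\kappa^*\approx4.911$ and large $K$, local algorithms violate at least a fraction $K^{-2}2^{-K}$ of the clauses. They proved a corresponding statement for low degree polynomials, which Huang and Sellke \cite{HS2} strengthened. Bresler and Huang conjectured that the failure begins at $\kappa=1$. These results concern the existence of a gap. We are not aware of matching bounds on its size for any $\kappa>1$.

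Exact algorithmic values are known for mean field spin glasses \cite{AMS,HS1}. The lower bounds there transfer to certain constraint satisfaction problems when $c\to\infty$ with $K$ fixed \cite{JMSS}. In that limit the field acting on a variable is Gaussian, and the relative gain over a random assignment tends to zero. In our regime the relative gain is of constant order, and it is governed by Poisson large deviations.

\section{Model and the main results}\label{sec:model}

\subsection{Random formulas and algorithms}

The variables are $x_1,\ldots,x_n\in\{-1,1\}$. A \emph{constraint} is an ordered $K$-tuple of literals, with repetitions allowed. In the SAT model it is violated when all its literals are false. In the XOR model it is violated when the number of true literals is even. A \emph{random formula of density $c$} is a multiset $\Phi$ consisting of a Poisson number, with mean $cn$, of independent uniform constraints. We write $V(x,\Phi)$ for the number of constraints violated by $x$, and $d(x,y)$ for Hamming distance. The abbreviation w.h.p.\ and the symbol $o(n)$ refer to $n\to\infty$ with $K$ fixed. The symbol $o_K(1)$ refers to $K\to\infty$.

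\begin{Defi}
Give the variables independent uniform labels in $[0,1]$. An algorithm is \emph{local} if the value it assigns to a variable is a fixed measurable function of the labelled depth-$r$ neighborhood of that variable in $\Phi$, where $r$ does not depend on $n$.
\end{Defi}

\begin{Defi}
An algorithm $\A$, possibly randomized, is \emph{stable} if
\[
\E\big[d\big(\A(\Phi+C),\A(\Phi)\big)^2\big]=o(n).
\]
Here $C$ is an independent uniform constraint, and the two runs share their internal randomness. There is no restriction on the running time.
\end{Defi}

For a local algorithm the expectation above is $O(1)$, so local algorithms are stable. Neighborhoods in $\Phi$ converge to a Poisson tree, in which each variable lies in a Poisson number, with mean $cK$, of constraints leading away from the root. By the law of large numbers for local functions, $V/n$ converges for each local algorithm, in probability and in mean, to a constant computed on this tree. The constant is the same if $\Phi$ has exactly $\lfloor cn\rfloor$ constraints. Let $\mathcal L(K,c)$ be the infimum of these constants over all local algorithms.

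\subsection{The optimal value}

\begin{theorem}\label{thm:sat}
Consider the SAT model with $c=\kappa2^K\ln K/K$, where $\kappa>0$ is fixed. Let $\theta^*=0$ for $\kappa\le1$, and
\[
\theta^*=\big(1-\kappa^{-1/2}\big)^2\qquad\text{for }\kappa>1 .
\]
For every $\epsilon>0$ there is $K_0(\kappa,\epsilon)$ such that the following hold for all $K\ge K_0$.
\begin{enumerate}
\item[(a)] Some local algorithm violates at most $(\theta^*+\epsilon)2^{-K}cn$ constraints w.h.p.
\item[(b)] Every stable algorithm violates at least $(\theta^*-\epsilon)2^{-K}cn$ constraints w.h.p.
\end{enumerate}
In particular, $\mathcal L(K,c)/(2^{-K}c)\to\theta^*$ as $K\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:xor}
Consider the XOR model with $c=\kappa\ln K/K$. Let $\theta^*=0$ for $\kappa\le1$, and
\[
\theta^*=\frac12-\frac{\sqrt{2\kappa-1}}{2\kappa}\qquad\text{for }\kappa>1 .
\]
Then the conclusions of Theorem \ref{thm:sat} hold with $cn$ in place of $2^{-K}cn$.
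\end{theorem}

We prove the two theorems together, using the following notation. Put
\[
h=\frac{n\ln K}{K},\qquad \mu=\kappa h .
\]
For SAT let $\bar\theta=1$ and $\theta_0=1$. For XOR let $\bar\theta=1-\theta$ and $\theta_0=1/2$. In both models $V(x,\Phi)$ is Poisson with mean $\theta_0\mu$ for each fixed $x$. The function
\[
\Delta(\theta)=\big(\sqrt{\bar\theta}-\sqrt\theta\big)^2
\]
decreases strictly from $1$ to $0$ on $[0,\theta_0]$, and $\theta^*$ is the least $\theta$ in this interval with $\kappa\Delta(\theta)\le1$. Both theorems say that the optimal number of violated constraints is $(\theta^*+o_K(1))\mu$. We write $I(u|v)=u\ln(u/v)-u+v$ for the Poisson rate function.

\subsection{Low degree polynomials}

A polynomial of low degree need not be stable in our sense. The next result covers this case. It holds for every $K$.

\begin{theorem}\label{thm:poly}
Fix $K\ge2$ and $c>0$ in either model. Let $g=g_n$ map formulas to $[-1,1]^n$, and suppose that
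\[
\E\|g(\Phi+C)-g(\Phi)\|_2^2=o(\ln n).
\]
Given $\Phi$, let $x$ have independent coordinates with means $g_i(\Phi)$. Then
\[
\liminf_n\E V(x,\Phi)/n\ge\mathcal L(K,c).
\]
The hypothesis holds if $g$ is obtained by truncating to $[-1,1]$ the coordinates of a polynomial map $P$ of degree $o(\ln n)$ in the multiplicities of the constraints, with $\E\|P(\Phi)\|_2^2=O(n)$.
\end{theorem}

\subsection{Proof plan}

The algorithm splits the variables into a bounded number of groups. From each group in turn it flips about $\delta n/K$ variables, each of which repairs slightly more constraints than it breaks. The lower bound has four steps.

\begin{enumerate}
\item We define a \emph{ladder}: a base assignment followed by $L$ assignments, each of which flips about $\delta n/K$ variables not flipped before. Given the base, there are roughly $e^{L\delta h}$ ladders. Old variables may change arbitrarily, since they cost no factor $\ln K$ in entropy. Structures which grow by a small number of new elements at each step were used by Wein \cite{Wein}.

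\item Suppose every assignment of a ladder violates at most $\theta\mu$ constraints, and undoing its new flips gains almost nothing. We show that this has probability at most about $e^{-\kappa\Delta(\theta)L\delta h}$. When $\theta<\theta^*$, this outweighs the number of ladders with a given base.

\item We run a stable algorithm on a slowly changing formula and extract such a ladder. The second condition in Step 2 comes from the penalized minimization. It is related to the principle, made rigorous for spin glasses in \cite{HS2}, that stable algorithms do not end in strict local optima.

\item It remains to pay for the base, which has entropy of order $n\gg h$. For XOR, only the set of constraints violated by the base matters, and this costs $O(h)$. For SAT we build $2K$ ladders on formulas with a common part. We choose the common part so that each base costs $Dh$, where $D$ is a large constant. Each ladder then involves mostly clauses which are irrelevant to the earlier ones. We replace the other clauses by fresh copies, which makes the $2K$ events independent.
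\end{enumerate}

\section{Poisson processes and some preliminary results}\label{sec:prelim}

Let $\Pi$ be a Poisson process with intensity $\nu$, whose points are uniform constraints carrying independent marks. We use the Poincar\'e inequality \cite[Chapter 18]{LP}: for square integrable $X$,
\begin{equation}\label{eq:poincare}
\Var X(\Pi)\le\int\E\big(X(\Pi+C)-X(\Pi)\big)^2\,\nu(dC).
\end{equation}
For a function $z(\Pi)\in\Sigma^n$, where $\Sigma$ is a fixed finite set, define
\[
\En(z)=\Big(\int\E\big[d\big(z(\Pi+C),z(\Pi)\big)^2\big]\,\nu(dC)\Big)^{1/2}.
\]
Call $z$ \emph{regular} if $\En(z)=o(n)$. The output of a deterministic stable algorithm is regular. If each coordinate $w_i$ is a function of $z^1_i,\ldots,z^j_i$, then
\begin{equation}\label{eq:subadd}
\En(w)\le\En(z^1)+\cdots+\En(z^j).
\end{equation}
We say that $X$ is \emph{concentrated} if $(X-\E X)/n\to0$ in probability.

\begin{lemma}\label{lem:conc}
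Let $z$ be regular. Then the number of coordinates at which $z$ takes a given value is concentrated. Further, let $\Pi'$ be the restriction of $\Pi$ to a set of marks, with $\E|\Pi'|=O(n)$. Then the number of points of $\Pi'$ which satisfy a given condition is concentrated, provided the condition depends only on the point and on the values of $z$ at its variables.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{eq:poincare}). For the second, count only the points all of whose variables have degree at most $R$ in $\Pi'$. Adding a point $C$ changes this count by at most $R\,d(z(\Pi+C),z(\Pi))$, plus $KR+1$ if $C$ is added to $\Pi'$. By (\ref{eq:poincare}) its variance is $o(n^2)$. The expected number of discarded points is at most $\epsilon_Rn$, where $\epsilon_R\to0$ as $R\to\infty$.
\end{proof}

A \emph{forecast} is a product measure $q$ on $\{-1,1\}^n$ whose marginal probabilities lie in the set $\{1/K,\ldots,(K-1)/K\}$. There are at most $K^n$ forecasts. Put
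\[
\Loss(y,q)=-\sum_i\ln q_i(y_i).
\]
This function is $(\ln K)$-Lipschitz in $y$, and at most $e^t$ assignments have loss at most $t$. Any product measure $\pi$ can be \emph{rounded} to the forecast with $q_i(1)=(\lfloor(K-2)\pi_i(1)\rfloor+1)/K$. For both signs $\sigma$ we then have $q_i(\sigma)\ge\max\{1/K,(1-2/K)\pi_i(\sigma)\}$. Hence, for $K\ge6$,
\begin{equation}\label{eq:round}
\Loss(y,q)\le\sum_i\min\Big\{\ln\frac1{\pi_i(y_i)},\ln K\Big\}+\frac{3n}K .
\end{equation}

A \emph{cube} is a set of assignments obtained by fixing some coordinates and leaving the others free. Given cubes $Q_1,\ldots,Q_M$, let $\cov(y)$ be the probability that $y$ agrees with some point of $Q_1\cup\cdots\cup Q_M$ on $K$ independent uniform coordinates. For a nonempty $\J\subset[M]$, average the marginals of the uniform measures on the cubes $Q_j$, $j\in\J$, and round the result. Call this forecast $q^\J$.

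The next lemma says that a well covered assignment is easy to forecast. It is a version for cubes of the relation between overlap entropy and new clauses found in \cite{BH}. Our proof is the halving argument of online learning.

\begin{lemma}\label{lem:cover}
Suppose each cube has at most $Sn/K$ free coordinates. If $\cov(y)\ge\eta>0$, then for some nonempty $\J$,
\[
\Loss(y,q^\J)\le\frac nK\Big(\frac{2\ln(MK)}\eta+2S+3\Big).
\]
\end{lemma}

\begin{proof}
For nonempty $\J$, let $p_i$ be the fraction of its cubes which allow the value $y_i$ at coordinate $i$. Put $\Lambda(\J)=n^{-1}\sum_i\min\{\ln(1/p_i),\ln K\}$. Draw the $K$ coordinates one at a time, and let $\J_j$ index the cubes consistent with $y$ on the first $j$ of them. By telescoping,
\[
\sum_{j=1}^K\mathbf 1\{\J_{j-1}\ne\emptyset\}\min\Big\{\ln\frac{|\J_{j-1}|}{|\J_j|},\ln K\Big\}\le\ln M+\ln K .
\]
The $j$-th term has mean $\E[\mathbf 1\{\J_{j-1}\neq\emptyset\}\Lambda(\J_{j-1})]$, and $\J_{j-1}\ne\emptyset$ with probability at least $\eta$. So some nonempty $\J$ has $\Lambda(\J)\le\ln(MK)/(K\eta)$.

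For this $\J$, let $f_i\le p_i$ be the fraction of cubes in which $i$ is free. The averaged marginal of $y_i$ is $p_i-f_i/2$. If $p_i\le1/2$, this is at least $p_i/2\ge p_i^2$. If $p_i>1/2$, it is at least $p_ie^{-2f_i}$, since $1-u\ge e^{-2u}$ on $[0,1/2]$. In both cases it is at least $p_i^2e^{-2f_i}$. Now use (\ref{eq:round}) and $\sum_if_i\le Sn/K$.
\end{proof}

\section{A local algorithm}\label{sec:alg}

In this section we prove part (a) of Theorems \ref{thm:sat} and \ref{thm:xor}. Fix $\theta\in(\theta^*,\theta_0)$, and put $\lambda=\kappa\ln K$. For $t\in[\theta,\theta_0]$ let $\zeta(t)=\sqrt{t\bar t}$. Then
\[
I(\zeta(t)|t)+I(\zeta(t)|\bar t)=\Delta(t)\le\Delta(\theta)<1/\kappa .
\]
By uniform continuity we can fix $\gamma\in(0,1)$ such that $\xi(t)=\zeta(t)+\gamma$ satisfies
\begin{equation}\label{eq:feasible}
\kappa\big[I(\xi(t)|t)+I(\zeta(t)|\bar t)\big]<1\qquad\text{for all }t\in[\theta,\theta_0].
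\end{equation}
Let $\delta>0$ be small, independently of $K$. Put $R=\lceil2/(\gamma\delta)\rceil$ and $f=R\delta/K$.

Each variable joins one of the groups $1,\ldots,R$ uniformly at random, and starts with the value $1$. At stage $r$, each variable of group $r$ computes two numbers. The first, $M$, is the number of violated constraints containing it. The second, $M'$, is the number of satisfied constraints which become violated if it alone is flipped. If $(M,M')=(u_r,v_r)$, the variable flips with probability $\rho_r$. All flips of a stage are simultaneous. This algorithm is local and runs in linear time.

We choose the parameters inductively, together with numbers $t_0=\theta_0,t_1,\ldots$ which do not depend on $K$. If $t=t_{r-1}<\theta$, the algorithm stops. Otherwise we take $u_r=\lfloor\lambda\xi(t)\rfloor$ and $v_r=\lfloor\lambda\zeta(t)\rfloor$, and we choose $\rho_r$ so that on the Poisson tree a variable of group $r$ flips with probability exactly $f$.

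\begin{prop}\label{prop:alg}
If $\delta$ is small and $K$ is large, these choices are possible. After stage $r$ the assignment violates $(t_r+o_K(1))\mu$ constraints w.h.p., where
\[
t_r=t_{r-1}-\gamma\delta+O(\delta^2)
\]
and the implied constant depends only on $\theta$.
\end{prop}

For small $\delta$ each stage lowers $t_r$ by at least $\gamma\delta/2$. So $t_r<\theta$ for some $r\le R$, and part (a) follows.

\begin{proof}
Root the Poisson tree at a variable of group $r$. It keeps its value until stage $r$, so the branches at the root evolve independently until then. Hence $M$ and $M'$ are independent Poisson variables. Call their means $\lambda m_r$ and $\lambda m_r'$. We include in the induction the claim that $m_r\to t$ and $m_r'\to\bar t$ as $K\to\infty$, where $t=t_{r-1}$. This is clear for $r=1$. By Stirling's formula and (\ref{eq:feasible}), the probability that $(M,M')=(u_r,v_r)$ is then at least $K^{-1+\alpha}$ for some $\alpha>0$ and all large $K$. This exceeds $f$, so $\rho_r\le1$ exists.

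Now root the tree at a constraint $C$. Condition on the groups of its variables, and let $k_r$ of them belong to group $r$. For each such variable, the counts over its other constraints have the law of $(M,M')$. These counts are independent for different variables, and independent of the history of $C$ before stage $r$. So, given that history, the $k_r$ variables flip independently. By the form of the Poisson law, a variable flips with probability
\[
f_1=\frac{fu_r}{\lambda m_r}\ \text{ if $C$ is violated},\qquad
f_2=\frac{fv_r}{\lambda m'_r}\ \text{ if flipping it alone would violate $C$},
\]
and with probability $f$ otherwise.

Consider SAT. If $C$ has a true literal in a group later than $r$, then up to stage $r$ its variables flip independently of their signs. So after stage $r$, every truth pattern of $C$ which has such a literal has probability exactly $2^{-K}$. In particular $m'_{r+1}=1$. Let $2^{-K}E_r$ be the conditional probability that $C$ is violated after stage $r$. Summing over the patterns before stage $r$ whose true literals all lie in group $r$, we get $E_0=1$ and
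\[
E_r=E_{r-1}(1-f_1)^{k_r}+k_rf_2(1-f)^{k_r-1}+\sum_{j\ge2}\binom{k_r}jf^j(1-f)^{k_r-j}.
\]
For XOR let $E_r$ be the conditional probability itself. Then $m'_{r+1}=1-m_{r+1}$, $E_0=1/2$, and
\[
E_r=E_{r-1}\frac{1+(1-2f_1)^{k_r}}2+(1-E_{r-1})\frac{1-(1-2f_2)^{k_r}}2 .
\]
In both models $E_r$ is a function of $k_1,\ldots,k_r$ which is bounded uniformly in $K$. The number of violated constraints is $\mu\,\E E_r+o(n)$ w.h.p. The number $m_{r+1}$ is the mean of $E_r$ given that one specified variable of $C$ lies in group $r+1$. With or without this conditioning, $k_j/K\to1/R$ in probability. So both means converge to the same limit $t_r$. With $\xi=\xi(t)$ and $\zeta=\zeta(t)$, the limit is
\begin{align*}
t_r&=te^{-\delta\xi/t}+\delta\zeta e^{-\delta}+1-(1+\delta)e^{-\delta}&&\text{for SAT},\\
t_r&=t\,\frac{1+e^{-2\delta\xi/t}}2+(1-t)\frac{1-e^{-2\delta\zeta/(1-t)}}2&&\text{for XOR}.
\end{align*}
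Both expressions equal $t-\delta(\xi-\zeta)+O(\delta^2)$.
\end{proof}

\section{Ladders}\label{sec:ladders}

In this and the next two sections we prove part (b). We may assume $\kappa>1$. Fix $0\le\theta<\theta^*$ and choose constants in the following order.
\begin{itemize}
\item Take $\eta>0$ with $\theta_1=\theta+2\eta<\theta^*$, and define $\varepsilon>0$ by $\kappa\Delta(\theta_1)=1+2\varepsilon$.
\item Take $\gamma,\delta\in(0,1)$ small in terms of $\kappa$ and $\theta_1$, as required in Propositions \ref{prop:sat} and \ref{prop:xor}, and with $3\delta<\kappa I(\theta_1|\theta_0)$. They are unrelated to the constants of Section \ref{sec:alg}.
\item Put $S_0=\kappa/\gamma+1$ and $D=5/\eta+S_0+2$.
\item Take an integer $L$ with $\varepsilon L\delta\ge D+S_0+\kappa+3$, and put $S=S_0+L\delta+1$.
\end{itemize}
Finally, $K$ is large in terms of these constants. None of the choices depends on the algorithm.

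\begin{Defi}
A \emph{ladder} consists of an assignment $y$, called its base, disjoint sets $N_0,\ldots,N_L\subset[n]$, and assignments $z^1,\ldots,z^L$. With $U_\ell=N_0\cup\cdots\cup N_\ell$, we require that $|N_0|\le S_0n/K$ and, for $1\le\ell\le L$,
\[
\Big||N_\ell|-\frac{\delta n}K\Big|\le\frac n{K^2},\qquad z^\ell=y\ \text{ outside }U_\ell,\qquad z^\ell=-y\ \text{ on }N_\ell .
\]
Let $w^\ell$ be $z^\ell$ with the coordinates in $N_\ell$ flipped back. The ladder \emph{fits} formulas $\Psi_1,\ldots,\Psi_L$ if, for every $\ell$,
\begin{equation}\label{eq:fit}
V(z^\ell,\Psi_\ell)\le\theta_1\mu,\qquad V(z^\ell,\Psi_\ell)-V(w^\ell,\Psi_\ell)\le3\gamma\delta h .
\end{equation}
In the XOR model we also require $|\Psi_\ell|\ge(1-\delta)\mu$.
\end{Defi}

The \emph{cube} of a ladder is the set of assignments equal to $y$ outside $U_L$. It has at most $Sn/K$ free coordinates, and it contains all $z^\ell$ and $w^\ell$. The \emph{shape} of a ladder consists of the sets $N_\ell$ and the sets $\{i:z^\ell_i\ne y_i\}$. For fixed $u>0$, the number of subsets of $[n]$ of size at most $un/K$ is at most $(eK/u)^{un/K}=e^{(u+o_K(1))h}$. Also $2^{LSn/K}=e^{o_K(1)h}$. Hence
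\begin{equation}\label{eq:shapes}
\text{the number of shapes is at most }e^{(S_0+L\delta+1)h}.
\end{equation}

Call $(\Psi_1,\ldots,\Psi_L)$ an \emph{ensemble} if there are independent random formulas $\Phi_A$, $A\subset[L]$, such that for every $\ell$ the formula $\Psi_\ell$ equals $\bigcup_{A\ni\ell}\Phi_A$ and has density $c$. We call $A$ the index set of the constraints of $\Phi_A$.

\begin{prop}\label{prop:sat}
In the SAT model, a fixed ladder fits an ensemble with probability at most $e^{-(1+\varepsilon)L\delta h}$.
\end{prop}

\begin{proof}
Put $a=\sqrt{\theta_1}$, $p=\delta+\delta^2$ and $\beta=(1-p/a)/(1-p)$. For small $\delta$ we have $0<\beta<1$ and $\ln(1/\beta)=\delta(1/a-1)+O(\delta^2)$. Give each clause a weight, which is a product of one factor for each $\ell$ in its index set $A$. The factor is $a$ if the clause is violated by $z^\ell$ but not by $w^\ell$, and $1/a$ in the opposite case. It is $\beta$ if both violate the clause, and $1$ if neither does. Let $W$ be the product of the weights of all clauses. If the ladder fits, then
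\begin{equation}\label{eq:Wlow}
W\ge\big(a^{3\gamma\delta h}\beta^{\theta_1\mu}\big)^L .
\end{equation}

We bound the mean weight of a uniform clause with index set $A$. Condition on the positions of the literals which are true under $y$, and on the variables in these positions. If one of these variables is outside $U_L$, the weight is $1$. Otherwise let $j\ge0$ be the least index such that $U_j$ contains all of them. The variables in the remaining positions are independent and uniform. Reveal them in steps $0,1,\ldots,L$, where step $\ell$ reveals those which lie in $N_\ell$.

For $\ell<j$, both $z^\ell$ and $w^\ell$ satisfy the clause, so the factor is $1$. If $j\ge1$, then $w^j$ satisfies the clause. The $j$-th factor is then $a$ or $1$, and it is known after step $j$. Now let $\ell>j$, $\ell\in A$. After step $\ell-1$ we know whether $w^\ell$ violates the clause. If it does not, it has a true literal in $U_{\ell-1}$. This literal is also true under $z^\ell$, and the factor is $1$. If $w^\ell$ violates the clause, the factor is $1/a$ when some variable falls in $N_\ell$, and $\beta$ otherwise. The first case has conditional probability at most $K|N_\ell|/(n-|U_L|)\le p$. Since $p/a+(1-p)\beta=1$, the factor has conditional mean at most $1$.

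We can therefore discard the factors with $\ell>j$, starting from the last. For a given $\ell\in A$, the event that $j=\ell$ and the $\ell$-th factor is $a$ is the event that $z^\ell$ violates the clause and the clause meets $N_\ell$. Its probability is
\[
2^{-K}\big(1-(1-|N_\ell|/n)^K\big)\ge2^{-K}(\delta-\delta^2).
\]
So the mean weight is at most $1-|A|(1-a)2^{-K}(\delta-\delta^2)$. The product formula for Poisson processes gives
\[
\E W\le\exp\big(-(1-a)(\delta-\delta^2)L\mu\big).
\]
Combine this with (\ref{eq:Wlow}) and Markov's inequality. Since $(1-a)-\theta_1(1/a-1)=(1-a)^2=\Delta(\theta_1)$, the ladder fits with probability at most
\[
\exp\big(-L\delta h\,[\kappa\Delta(\theta_1)-O(\gamma+\delta)]\big).
\]
The implied constant depends only on $\kappa$ and $\theta_1$, so the error term is less than $\varepsilon$ for small $\gamma,\delta$.
\end{proof}

In the XOR model, call the \emph{status} of a constraint the bit which says whether the base violates it. Whether $z^\ell$ or $w^\ell$ violates a constraint is determined by the shape, the status, and the tuple of variables.

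\begin{prop}\label{prop:xor}
In the XOR model, fix a shape. There is a positive weight, depending on the index set, the variables and the status of a constraint, with the following properties.
\begin{enumerate}
\item[(i)] For each index set and each status, the mean weight over a uniform tuple of variables is $1+o_K(1)$, uniformly in the shape.
\item[(ii)] If a ladder of this shape fits, the product $W$ of the weights of all constraints is at least $e^{(1+\varepsilon)L\delta h}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $a=\sqrt{\theta_1/(1-\theta_1)}<1$ and $p=(1-e^{-2\delta})/2$. Let $\beta=(1-p+p/a)^{-1}<1$ and $\beta'=(1-p+pa)^{-1}>1$. The weight of $C$ is again a product over $\ell\in A$. The $\ell$-th factor is $a^{V(z^\ell,C)-V(w^\ell,C)}$, multiplied by $\beta$ if $w^\ell$ violates $C$ and by $\beta'$ otherwise.

The numbers of positions which fall in $N_0,N_1,\ldots,N_L$ are within $o_K(1)$, in total variation, of independent Poisson variables with means $K|N_0|/n,\delta,\ldots,\delta$. Given these numbers, the variables are independent and uniform in their sets. The weight is bounded independently of $K$, so for (i) we may use the Poisson law. The status and the variables in $U_{\ell-1}$ determine $V(w^\ell,C)$. The value $V(z^\ell,C)$ differs from it exactly when the number of positions in $N_\ell$ is odd, which has conditional probability $p$. So every factor has conditional mean $1$, and (i) follows.

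The contribution of the index $\ell$ to $\ln W$ is
\[
\big(V(w^\ell,\Psi_\ell)-V(z^\ell,\Psi_\ell)\big)\ln\frac{\beta}{a\beta'}-V(z^\ell,\Psi_\ell)\ln\frac{\beta'}\beta+|\Psi_\ell|\ln\beta' .
\]
For small $\delta$ the first logarithm lies between $0$ and $\ln(1/a)$. Also $\ln\beta'=\delta(1-a)+O(\delta^2)$ and $\ln(1/\beta)=\delta(1/a-1)+O(\delta^2)$. If the ladder fits, the contribution is therefore at least
\[
\delta\mu\big[(1-\theta_1)(1-a)-\theta_1(1/a-1)-O(\gamma+\delta)\big]=\delta h\big[\kappa\Delta(\theta_1)-O(\gamma+\delta)\big].
\]
This proves (ii) for small $\gamma,\delta$.
\end{proof}

\section{Constructing ladders from a stable algorithm}\label{sec:construct}

Suppose that a stable algorithm $\A$ violates at most $\theta\mu$ constraints with probability bounded away from zero, along a subsequence of $n$. We work along this subsequence. By Markov's inequality we can fix the internal randomness so that both this property and stability are preserved. Lemma \ref{lem:conc} then gives
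\begin{equation}\label{eq:assume}
\E V(\A(\Phi),\Phi)\le\theta\mu+o(n).
\end{equation}
Let $\En_0=o(n)$ be the value of $\En$ for the output of $\A$. The number $s$ and the times chosen below are deterministic, but they may depend on $n$.

\subsection{The common part of the formulas}

For $s\in[0,1]$ write $\Phi=F\cup F'$, where $F$ and $F'$ are independent, with densities $(1-s)c$ and $sc$. Let $y=\A(\Phi)$, and define
\[
G(F)=\min_q\E[\Loss(y,q)\,|\,F],\qquad H(s)=\E G(F).
\]
Let $q^F$ be a minimizing forecast.

\begin{lemma}\label{lem:H}
The function $H$ is continuous, and $H(0)\le3n/K$. For any sequence $s=s(n)$, the variable $\Loss(y,q^F)$ is concentrated around $H(s)$. If $q$ is a random forecast such that $(F,q)$ is independent of $F'$, then $\E\Loss(y,q)\ge H(s)$, and $\Loss(y,q)\ge H(s)-h$ w.h.p.
\end{lemma}

\begin{proof}
$H(s)$ is the minimum of $\E\Loss(y,q(F))$ over all maps $q(\cdot)$. If the same $\Phi$ is split at levels $s$ and $s'$, the two versions of $F$ can be made equal except with probability at most $|s-s'|cn$. Losses are at most $n\ln K$, so $H$ is continuous. The bound on $H(0)$ follows from (\ref{eq:round}).

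We have $|G(F+C)-G(F)|\le\ln K\cdot\E[d(\A(\Phi+C),\A(\Phi))\,|\,F]$. By (\ref{eq:poincare}), $\Var G(F)\le(\En_0\ln K)^2=o(n^2)$. Given $(F,q)$, the variable $\Loss(y,q)$ has mean at least $G(F)$, with equality for $q=q^F$. By (\ref{eq:poincare}) applied to $F'$, its expected conditional variance is also at most $(\En_0\ln K)^2$. The remaining claims follow.
\end{proof}

In the XOR model we take $s=1$. In the SAT model we take $s=1$ if $H(1)\le Dh$, and otherwise we choose $s<1$ with $H(s)=Dh$. Passing to a further subsequence, we may assume that the same case occurs for all $n$.

\subsection{Rounds}

The construction has $B$ rounds, where $B=2K$ for SAT and $B=1$ for XOR. Take the following independent objects: the formula $F$; spare copies $F^1,\ldots,F^B$ of it; and Poisson processes $\Pi^1,\ldots,\Pi^B$ of uniform constraints, each arriving on the time line $\mathbb R$ at rate $scn$. Together they form one marked Poisson process, to which $\En$ and regularity refer. The \emph{snapshot} $\Pi^b_t$ is the formula consisting of the constraints of $\Pi^b$ which arrive in $(t-1,t]$.

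Let $Q_1,\ldots,Q_{b-1}$ be the cubes produced in the earlier rounds. Let $O_b$ be the set of all constraints which are violated by some point of one of these cubes. Thus $O_1=\emptyset$. Define
\begin{equation}\label{eq:Psi}
y^b_t=\A(F\cup\Pi^b_t),\qquad \Psi^b_t=(F\setminus O_b)\cup(F^b\cap O_b)\cup\Pi^b_t .
\end{equation}
So the algorithm runs on the original formula, but we evaluate it on a formula in which the part of $F$ relevant to earlier rounds has been replaced.

\begin{prop}\label{prop:construct}
For each $b\le B$ there are times $0<t^b_1<\cdots<t^b_L$, and random sets and assignments which w.h.p.\ form a ladder with base $y^b_0$ that fits $\Psi^b_{t^b_1},\ldots,\Psi^b_{t^b_L}$. The assignments and the indicators of the sets are regular, and they depend only on $F,F^1,\ldots,F^b$ and $\Pi^1,\ldots,\Pi^b$.
\end{prop}

\begin{proof}
We use induction on $b$ and drop the superscript $b$ from $y$, $\Psi$ and $t$. Membership of a constraint in $O_b$ is determined by the constraint and by the values of regular functions at its variables. So Lemma \ref{lem:conc} shows that $V(z,\Psi_t)$ is concentrated for every regular $z$.

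\medskip\noindent\emph{Step 1: the replacement costs little.} We claim that
\begin{equation}\label{eq:replace}
\E V(y_0,\Psi_0)\le(\theta+\eta)\mu+o(n).
\end{equation}
If $s=1$ or $b=1$, this follows from (\ref{eq:assume}). Otherwise we are in the SAT model and $H(s)=Dh$. Consider the forecasts $q^\J$ built from $Q_1,\ldots,Q_{b-1}$. Their number does not depend on $n$, and jointly with $F$ they are independent of $\Pi^b_0$. By Lemma \ref{lem:H}, w.h.p.\ all of them satisfy $\Loss(y_0,q^\J)\ge(D-1)h>5h/\eta$. Since $b\le2K$, the bound in Lemma \ref{lem:cover} is at most $5h/\eta$ for large $K$. Hence $\cov(y_0)<\eta$ w.h.p.

Each tuple of variables carries exactly one clause violated by $y_0$. This clause is in $O_b$ exactly when $y_0$ agrees on the tuple with a point of an earlier cube. The formula $F^b$ is independent of $(y_0,O_b)$. So the expected number of clauses of $F^b\cap O_b$ violated by $y_0$ is $(1-s)\mu\,\E\cov(y_0)\le\eta\mu+o(n)$. With (\ref{eq:assume}), this proves (\ref{eq:replace}).

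\medskip\noindent\emph{Step 2: penalized minimization.} Consider assignments which are functions of $F,F^1,\ldots,F^b$, of $\Pi^1,\ldots,\Pi^{b-1}$, and of finitely many snapshots of $\Pi^b$. Let $\Z_j$ be the class of those with $\En(z)\le(L+2)^j\En_0$. These classes increase with $j$, contain $y_0$, and are invariant under time shifts of $\Pi^b$. Put
\[
J_t(z)=\E\big[V(z,\Psi_t)+\gamma\ln K\cdot d(z,y_t)\big].
\]
The numbers $\inf_{\Z_j}J_0$ are nonincreasing in $j$. By (\ref{eq:replace}) they lie in $[0,\mu]$ for large $n$. So for some $j\le2\kappa/(\gamma\delta)$, the infima over $\Z_j$ and $\Z_{j+1}$ differ by at most $\gamma\delta h/2$. Choose $z_0\in\Z_j$ with
\[
J_0(z_0)\le\min\Big\{J_0(y_0),\ \inf_{\Z_j}J_0+\gamma\delta h/2\Big\}.
\]
Let $z_t$ be the same function, applied with all snapshot times increased by $t$. Since $j$ is bounded, all members of $\Z_{j+1}$ are regular. By stationarity, for every $t$,
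\begin{equation}\label{eq:zt}
\E V(z_t,\Psi_t)\le(\theta+\eta)\mu+o(n),\qquad \E d(z_t,y_t)\le\frac{\mu}{\gamma\ln K}=\frac{\kappa n}{\gamma K}.
\end{equation}
Also $J_t(z_t)\le J_t(w)+\gamma\delta h$ for every $w\in\Z_{j+1}$. By the triangle inequality,
\begin{equation}\label{eq:optimal}
\E\big[V(z_t,\Psi_t)-V(w,\Psi_t)\big]\le\gamma\ln K\cdot\E d(z_t,w)+\gamma\delta h,\qquad w\in\Z_{j+1}.
\end{equation}

\medskip\noindent\emph{Step 3: choosing the times.} Let $t_0=0$, and let $N_0$ be the set where $z_0$ and $y_0$ differ. Suppose $t_{\ell-1}$ and $U=U_{\ell-1}$ have been constructed. Let $N(t)$ be the set of coordinates outside $U$ at which $z_t$ differs from $y_0$. Then $N(t_{\ell-1})=\emptyset$. For fixed $n$, the function $\E|N(t)|$ is continuous, because a small shift leaves finitely many snapshots unchanged with probability close to one.

Take $t>t_{\ell-1}$ exceeding by at least $1$ all the snapshot times on which $y_0$ and $U$ depend. Then $\Pi^b_t$ is independent of $(F,y_0,U)$. We claim that $\E|N(t)|>\delta n/K$ for all large $n$. Suppose this fails for infinitely many $n$.

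If $s<1$, let $q$ be the rounding of the uniform measure on the assignments equal to $y_0$ outside $U$. Outside $U$, the assignments $y_t$ and $y_0$ differ in at most $|N(t)|+d(z_t,y_t)$ coordinates. By (\ref{eq:round}) and (\ref{eq:zt}),
\[
\E\Loss(y_t,q)\le(\delta+\kappa/\gamma)h+(S+3)n/K<Dh=H(s).
\]
This contradicts Lemma \ref{lem:H}.

If $s=1$, then $\Psi_t=\Pi^b_t$ is independent of $(y_0,U)$. By Lemma \ref{lem:conc} and (\ref{eq:zt}), w.h.p.\ $|U|\le Sn/K$, $|N(t)|\le2\delta n/K$ and $V(z_t,\Psi_t)\le\theta_1\mu$. Given $(y_0,U)$, the first two bounds leave at most $e^{3\delta h}$ possibilities for $z_t$. By the Poisson tail bound, each of them violates at most $\theta_1\mu$ constraints with probability at most $e^{-\mu I(\theta_1|\theta_0)}$. This contradicts $3\delta<\kappa I(\theta_1|\theta_0)$.

The claim follows. So we can choose $t_\ell>t_{\ell-1}$ with $\E|N(t_\ell)|=\delta n/K$. Put $N_\ell=N(t_\ell)$ and $z^\ell=z_{t_\ell}$.

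\medskip\noindent\emph{Step 4: the ladder fits.} The indicator of $N_\ell$ and the assignment $w^\ell$ are coordinatewise functions of $y_0,z_{t_0},\ldots,z_{t_\ell}$. By (\ref{eq:subadd}) they are regular, and $w^\ell\in\Z_{j+1}$. Lemma \ref{lem:conc} and (\ref{eq:zt}) show that w.h.p.\ the sets $N_\ell$ have the required sizes and the first inequality of (\ref{eq:fit}) holds. Since $d(z^\ell,w^\ell)=|N_\ell|$, inequality (\ref{eq:optimal}) gives
\[
\E\big[V(z^\ell,\Psi_{t_\ell})-V(w^\ell,\Psi_{t_\ell})\big]\le2\gamma\delta h .
\]
By concentration, the second inequality of (\ref{eq:fit}) holds w.h.p. In the XOR model $|\Psi_{t_\ell}|$ is Poisson with mean $\mu$, so the additional requirement holds w.h.p.\ as well.
\end{proof}

\section{Completing the lower bounds}\label{sec:finish}

We show that the ladders given by Proposition \ref{prop:construct} w.h.p.\ do not exist. This contradiction proves part (b) of both theorems.

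\begin{proof}[Proof of Theorem \ref{thm:sat}(b)]
By Lemma \ref{lem:H} and the choice of $s$, w.h.p.\ all the bases satisfy $\Loss(y^b_0,q^F)\le(D+1)h$. Call a sequence of $B$ ladders admissible if there is one forecast under which all its bases have loss at most $(D+1)h$. By (\ref{eq:shapes}), the number of admissible sequences is at most
\[
K^n\exp\big(B(D+S_0+L\delta+2)h\big).
\]

Fix an admissible sequence. Let $R_b$ be the set of clauses violated by some point of its $b$-th cube. Define $\Psi^b_t$ by (\ref{eq:Psi}), with the deterministic set $O_b=R_1\cup\cdots\cup R_{b-1}$. Then $(F\setminus O_b)\cup(F^b\cap O_b)$ is a random formula of density $(1-s)c$. Hence the formulas $\Psi^b_{t^b_1},\ldots,\Psi^b_{t^b_L}$ form an ensemble.

Whether the $b$-th ladder fits them depends only on their clauses in $R_b$. It is therefore determined by $F^b$, $\Pi^b$ and the restriction of $F$ to $R_b\setminus O_b$. The sets $R_b\setminus O_b$ are disjoint, so the $B$ events are independent. By Proposition \ref{prop:sat}, they all occur with probability at most $e^{-B(1+\varepsilon)L\delta h}$.

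By the choice of $L$, the probability that some admissible sequence fits is at most
\[
K^n\exp\big(B(D+S_0+2-\varepsilon L\delta)h\big)\le K^ne^{-Bh}=K^{-n}.
\]
This contradicts Proposition \ref{prop:construct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:xor}(b)]
Here $s=1$ and $B=1$, so $\Psi_t=\Pi^1_t$ and the base is $y_0=\A(\Psi_0)$. Given $\Psi_0$, the constraints which arrive after time $0$ form a Poisson process with uniform tuples of variables and independent uniform statuses. The statuses of the constraints in $\Psi_0$ depend on the algorithm, and we sum over all possibilities for them.

Fix a shape, and use the weights of Proposition \ref{prop:xor} for $\Psi_{t_1},\ldots,\Psi_{t_L}$. Let $\overline W\ge W$ be the product obtained from $W$ by replacing the weight of each constraint of $\Psi_0$ with the sum of its weights for the two statuses. This sum has mean $2+o_K(1)$, and the expected size of $\Psi_0$ is $\mu$. The other constraints with nonempty index set have mean weight $1+o_K(1)$, and their expected number is at most $L\mu$. The product formula gives
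\[
\E\overline W=e^{(1+o_K(1))\mu}\le e^{(\kappa+1)h}.
\]
By Markov's inequality, Proposition \ref{prop:xor}(ii) and (\ref{eq:shapes}), some ladder with base $y_0$ fits with probability at most
\[
\exp\big((S_0+\kappa+2-\varepsilon L\delta)h\big)\le e^{-h}.
\]
This contradicts Proposition \ref{prop:construct}.
\end{proof}

\section{Application to low degree polynomials}\label{sec:poly}

Bresler and Huang \cite{BH} showed that polynomials can simulate local algorithms. Theorem \ref{thm:poly} goes in the opposite direction. The local rule inserts the neighborhood of a variable into a fixed auxiliary formula and evaluates $g$ there. We choose the depth so that the constraints at the boundary have little influence.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $\nu$ be the intensity of $\Phi$, which has total mass $cn$. Let $\Phi'$ be an independent copy of $\Phi$. For a set $T$ of variables, let $\Phi[T]$ consist of the constraints of $\Phi$ which meet $T$ and the constraints of $\Phi'$ which avoid $T$. Let $T_r(i)$ be the set of variables joined to $i$ by a chain of at most $r$ constraints of $\Phi$. For $C\in\Phi$ let $T_r(C)=\bigcup_{i\in C}T_r(i)$. Each of these sets can be found by examining only constraints which meet it. Given those constraints, the ones which avoid it are still a Poisson process, and replacing them with those of $\Phi'$ does not change the law.

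Let $v_C(g)$ be the probability that the rounding of $g$ violates $C$. It is $1$-Lipschitz in each coordinate belonging to $C$. By the previous paragraph,
\begin{equation}\label{eq:samelaw}
\E\sum_{C\in\Phi}v_C\big(g(\Phi[T_r(C)])\big)=\E V(x,\Phi).
\end{equation}

Let $\Gamma_r(i)$ be the set of all constraints which meet $T_{r+1}(i)$ and avoid $T_r(i)$. Put
\[
Y_r(i)=\int_{\Gamma_r(i)}\big(g_i(\Phi+C')-g_i(\Phi)\big)^2\,\nu(dC').
\]
For fixed $i$ the sets $\Gamma_r(i)$ are disjoint, so $\sum_r\sum_i\E Y_r(i)=o(n\ln n)$. Fix a small $\alpha=\alpha(K,c)>0$. Then there is $r\le\alpha\ln n$ with $\sum_i\E Y_r(i)=o(n)$. Define $\hat g_i=g_i(\Phi[T_r(i)])$.

Let $\mathcal G_i$ be generated by the constraints of $\Phi$ which meet $T_r(i)$. It determines the constraints $C$ containing $i$, and also the sets $T_r(i)\subset T_r(C)\subset T_{r+1}(i)$. Given $\mathcal G_i$, the formulas $\Phi[T_r(i)]$ and $\Phi[T_r(C)]$ both have the conditional law of $\Phi$. They differ by an independent resampling on a subset of $\Gamma_r(i)$. By (\ref{eq:poincare}),
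\[
\E\big[\big(\hat g_i-g_i(\Phi[T_r(C)])\big)^2\,\big|\,\mathcal G_i\big]\le2\,\E[Y_r(i)\,|\,\mathcal G_i].
\]
The degrees of the variables have bounded second moments. So the Cauchy--Schwarz inequality gives
\[
\E\sum_i\sum_{C\ni i}\big|\hat g_i-g_i(\Phi[T_r(C)])\big|=o(n).
\]
With (\ref{eq:samelaw}), this shows that $\E\sum_{C\in\Phi}v_C(\hat g)=\E V(x,\Phi)+o(n)$.

Fix a value of $\Phi'$ for which the left side is at most its average. Now $\hat g_i$ is a function of the depth-$(r+1)$ neighborhood of $i$, including the names in $[n]$ of its variables. For small $\alpha$, the neighborhood of this depth around a typical constraint has at most $n^{1/3}$ variables w.h.p. Exploring it one constraint at a time couples it, with failure probability $o(1)$, to the Poisson tree with independent uniform names from $[n]$.

For each fixed $n$ we obtain a local algorithm for formulas of any size. The labels supply names in $[n]$ and the coins for rounding. The rule is $\hat g$, with an arbitrary value when two names in a neighborhood coincide. By the coupling, its value on the Poisson tree is at most $\E V(x,\Phi)/n+o(1)$. This value is at least $\mathcal L(K,c)$, which proves the first statement.

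Finally, expand a polynomial $P_i$ in products of Charlier polynomials of the multiplicities. These products are orthogonal, and the integral on the right side of (\ref{eq:poincare}) multiplies the squared norm of each term by its degree. Hence
\[
cn\,\E\|P(\Phi+C)-P(\Phi)\|_2^2\le\deg(P)\,\E\|P(\Phi)\|_2^2=o(n\ln n).
\]
Truncation does not increase differences, so the second statement follows.
\end{proof}

\section{Discussion}\label{sec:discussion}

Our lower bounds apply to classes of algorithms and say nothing about running time. The XOR model shows the difference: at the densities of Theorem \ref{thm:xor} the system is solvable, and Gaussian elimination solves it. For SAT we know of no polynomial time algorithm which improves on Theorem \ref{thm:sat}.

We used stability only to obtain concentration, through (\ref{eq:poincare}). This is where the scale $\sqrt n$ comes from, and the proof does not cover all algorithms of sublinear sensitivity. We expect the value to be the same for them. Theorem \ref{thm:poly} suggests a stronger statement, which does not involve large $K$.

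\begin{conj}
For every $K$ and $c$, Theorem \ref{thm:poly} remains true with $o(n)$ in place of $o(\ln n)$.
\end{conj}

We also kept $\kappa$ fixed as $K$ grows. For large $\kappa$, Theorem \ref{thm:sat} says that the gain over a random assignment is about $2\sqrt{\mu h}$. It is natural to expect this at all higher densities. Our argument does not give it, because the error $\eta\mu$ in (\ref{eq:replace}) is too large when $\kappa$ grows quickly with $K$.

Finally, the questions of \cite{Gam04} about the shape of the limit near its critical point can be asked about $\mathcal L(K,c)$ for fixed $K$. Our result shows that the curve obtained as $K\to\infty$ is differentiable at its critical point, with exponent $2$. We do not know whether $\mathcal L(K,\cdot)$ has the same exponent for a fixed $K\ge3$.

\end{document}
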